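\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T_\varepsilon}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\tr}{{\rm Tr}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exponential Relaxation to Equilibrium for Quartic Field Theories in the Entire Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gibbs measures of an $N$-component field on a torus of dimension $d\le4$, with kinetic operator $(-\Delta)^s$ and an arbitrary positive quartic interaction. We cover the whole range $d/4<s\le d/2$ in which the model is singular and subcritical. As $s$ approaches $d/4$, the mass must be renormalized to arbitrarily high order. We prove a logarithmic Sobolev inequality, at every coupling, with a constant independent of the lattice spacing. We then couple the field to a heat bath, whose noise may be weaker at high frequencies. Again uniformly in the lattice spacing, we bound the trace of the Langevin semigroup and show that the law of the field relaxes exponentially fast from every initial configuration, also in the presence of a Hamiltonian drift. No correlation inequalities are used.
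\end{abstract}

\section{Introduction}

A magnet near its critical point is described by a field $\phi$, with values in $\R^N$, whose energy is
\begin{equation}\label{ham0}
\frac12\int\phi\cdot\big((-\Delta)^s+1\big)\phi\,\dd x+\int P(\phi)\,\dd x ,
\end{equation}
where $P$ is a positive quartic form. The value $s=1$ corresponds to short-range forces and $s<1$ to long-range forces; see \cite{BMS}. For $N=2$ and $P=|\phi|^4$, the functional (\ref{ham0}) also generates a defocusing fractional Schr\"odinger equation.

If $s\le d/2$, the Gibbs measure of (\ref{ham0}) lives on distributions, and it has to be defined with an ultraviolet cutoff and a divergent mass counterterm. The interaction is {\em subcritical} when $s>d/4$. The counterterm must then be computed to order
\begin{equation}\label{n0}
n_0=\left\lfloor\frac{2s}{4s-d}\right\rfloor
\end{equation}
in perturbation theory. Thus $n_0=1$ for $\Phi^4_2$, $n_0=2$ for $\Phi^4_3$, and $n_0\to\infty$ as $s\downarrow d/4$. For $d=3$ and $3/4<s<1$, the measures were constructed by Duch, Gubinelli and Rinaldi \cite{DGR}. A priori bounds for a related equation in its full subcritical range are due to Chandra, Moinat and Weber \cite{CMW}.

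One would like to know that such a field, placed in a heat bath, reaches equilibrium at a rate that does not depend on the cutoff. The standard way to express this is a logarithmic Sobolev inequality \cite{Gr}. Convexity is of no help here, because the counterterm produces ever deeper wells as the cutoff is removed.

Spectral gaps for the continuum $\Phi^4_2$ and $\Phi^4_3$ dynamics on a torus were obtained in \cite{TW,HS} from support theorems. Exponential ergodicity of $\Phi^4_3$ in infinite volume at weak coupling is proved in \cite{DHYZ}. The result closest to ours is due to Bauerschmidt and Dagallier \cite{BD}. They prove the logarithmic Sobolev inequality for $N=1$, $s=1$ and $d=2,3$, at every coupling in finite volume, and uniformly in the volume throughout the high-temperature phase. They combine the criterion of \cite{BB} with a correlation inequality for one-component ferromagnets \cite{DSS} and with skeleton inequalities. For the sine-Gordon model, the inequality of \cite{BB} has recently been extended to the full subcritical regime by Radu \cite{Ra}. For fractional quartic models, the recent mass gap theorem of Duch and Gubinelli \cite{DG} concerns the range in which Wick ordering suffices. To our knowledge, the logarithmic Sobolev inequality has been open for all quartic models with $n_0>2$, even for $N=1$.

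In this paper we prove it, on a fixed torus, for all $d/4<s\le d/2$, all $N$ and all $P$. We also prove a stronger inequality, which bounds the trace of the semigroup and its transition density. Our starting point is the work of Carlen, Fr\"ohlich and Lebowitz \cite{CFL} on the one-dimensional focusing Schr\"odinger equation. They show that the growth of the potential under dilations of the field can take the place of convexity: it makes the semigroup trace-class, and a gap follows because the ground state is simple. We give a form of this argument that survives renormalization to any order.

The models and the results are described precisely in the next section.

\section{Precise formulation of the problem}

Fix $d\le4$, $d/4<s\le d/2$ and $N\ge1$. Let $P$ be a homogeneous polynomial of degree four on $\R^N$ such that $P(y)\ge p_0|y|^4$, with $p_0>0$. No symmetry or convexity of $P$ is assumed.

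For $1/\eps\in\mathbb N$, let $\T=(\eps\mathbb Z/\mathbb Z)^d$. Integrals over $\T$ are sums with weight $\eps^d$, so that $\T$ has volume one. Let $\K=L^2(\T;\R^N)$. We write $\|\cdot\|_p$ for $L^p$ norms, $D$ for the gradient in $\K$, and $\Delta$ for the nearest-neighbour Laplacian. We set
$$A=(-\Delta)^s+1,\qquad \Lambda=(1-\Delta)^{1/2}.$$

\subsection{The Gibbs measures}

Let $\mu_0$ be the centred Gaussian measure on $\K$ with covariance $A^{-1}$. The counterterms are the usual perturbative ones. Given symmetric $N\times N$ matrices $M^{(1)},\dots,M^{(n_0)}$, put
$$V^z(\phi)=z\int P(\phi)\,\dd x+\frac12\sum_{n=1}^{n_0}z^n\langle\phi,M^{(n)}\phi\rangle ,$$
and expand $-\log\int e^{-V^z(\phi+\psi)}\dd\mu_0(\psi)$ as a formal power series in $z$. The coefficient of $z^n$ is a polynomial in $\phi$. Up to a constant, $M^{(n)}$ enters it only through the term $\frac12\langle\phi,M^{(n)}\phi\rangle$. We fix $M^{(1)},\dots,M^{(n_0)}$, in this order, by requiring that the quadratic part of this coefficient vanish on constant fields.

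Let $M$ be any symmetric matrix with $|M|\le m_0$; it may depend on $\eps$. We define $M_\eps=M+\sum_nM^{(n)}$ and
\begin{equation}\label{gibbs}
V(\phi)=\int P(\phi)\,\dd x+\frac12\langle\phi,M_\eps\phi\rangle,\qquad
\dd\mu=\mathcal Z^{-1}e^{-V}\dd\mu_0 .
\end{equation}
Thus $\mu$ is the Gibbs measure of $H=\frac12\langle\phi,A\phi\rangle+V$. Since $M$ is arbitrary, every prescription that differs from ours by a bounded amount is included. For $d=3$, $s=1$ and $P=\lambda\phi^4/4$, one recovers the counterterm of \cite{BD}.

\subsection{The heat bath}

Fix exponents
\begin{equation}\label{gam}
0\le\gamma<\gamma'<\min(s,\,4s-d),\qquad b=\frac{2\gamma'}{\gamma'-\gamma},
\end{equation}
and let $\sigma=\Lambda^{-\gamma}$. White noise corresponds to $\gamma=0$, and then $b=2$. Let $\Omega$ be any antisymmetric operator on $\K$, let $w$ be a Brownian motion in $\K$, and consider
\begin{equation}\label{sde}
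\dd\phi=\Omega DH(\phi)\,\dd t-\sigma^2DH(\phi)\,\dd t+\sqrt2\,\sigma\,\dd w .
\end{equation}
For $\Omega=0$ this is the Langevin equation. If $N=2$ and $\Omega$ is multiplication by $-i$, it is a nonlinear Schr\"odinger equation with noise, of the type studied in \cite{CFL}. The symmetric part of the generator is $-\HH$, where $\HH$ is the operator associated with the closure of
$$\E(f)=\int\|\sigma Df\|_2^2\,\dd\mu,\qquad f\in C_b^\infty(\K).$$

Throughout, constants $c,C,C'$ may depend on $d,s,N,P,m_0,\gamma,\gamma'$, but {\em never on $\eps$ or $\Omega$}. Writing $\Ent(\rho)=\int\rho\log(\rho/\int\rho\,\dd\mu)\,\dd\mu$, we shall prove that
\begin{align}
\Ent(f^2)&\le C\,\E(f),\label{lsi}\\
\Ent(f^2)&\le\delta\,\E(f)+C(1+\delta^{-b})\int f^2\dd\mu\qquad\text{for all }\delta>0;\label{slsi}
\end{align}
see Theorem \ref{main}. We deduce in Theorem \ref{flow} that $\tr\,e^{-t\HH}\le\exp C(1+t^{-b})$, and that the transition density of (\ref{sde}) with respect to $\mu$ converges to $1$ uniformly and exponentially fast.

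\subsection{Dilations in place of convexity}

In \cite{CFL}, conjugation by $e^{-V/2}$ turns $\HH$ into
$$\HH_0+\tfrac14\|\sigma DV\|_2^2+\tfrac12\HH_0V,$$
where $\HH_0$ is the corresponding operator for $V=0$. The function $\HH_0V$ contains the derivative of $V$ along the dilation field $\sigma^2A\phi$. If $\sigma$ is not too small, the contribution of the confining part of $V$ to this derivative dominates all the negative terms, and the trace of $e^{-t\HH}$ can be estimated. A related mechanism underlies Rosen's lemma \cite{Ros}.

For our models this effective potential diverges with the cutoff. We therefore apply the dilation to a different object. We represent measures on $\K$ by drifts, as in \cite{Fo,Le,BG}, and dilate the drift of a given measure {\em about the drift of $\mu$ itself}. Along this dilation the free energy is a polynomial
$$\varphi(r)=b_2r^2+b_3r^3+b_4r^4 .$$
The relative entropy is $\varphi(1)$, and the Fisher information controls $\varphi'(1)$. In the difference $\varphi'(1)-2\varphi(1)=b_3+2b_4$ the quadratic term has dropped out, and the quartic term has the good sign. Most of our work goes into bounding $b_3$. The simplicity of the ground state, which gives no uniform estimate, is replaced by an argument with a stopping time.

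The plan of the paper is as follows. Section 3 contains the bounds that we need from perturbation theory. In Section 4 we use them to prove a stability estimate for the free energy. The inequalities (\ref{lsi}) and (\ref{slsi}) are proved in Section 5 and applied to the stochastic flow in Section 6. In Section 7 we remove the cutoff.

\section{Estimates on the effective interaction}

This section follows the flow equation method of Polchinski \cite{Po} and of Keller, Kopper and Salmhofer \cite{KKS}. We include the proofs because we need particular norms.

Let $\alpha_0=d/2-s$. We choose $\alpha>\alpha_0$ so close to $\alpha_0$ that, with $\kappa=2s-2\alpha$,
\begin{equation}\label{alpha}
\alpha<1,\qquad\kappa>\gamma',\qquad\alpha-\kappa<\alpha_0,\qquad n_0<2s/\kappa<n_0+1 .
\end{equation}
This is possible because $\alpha_0<d/4\le1$ and $2s-2\alpha_0=4s-d$.

\subsection{Decomposition into scales}

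Choose $\vartheta\in C_c^\infty((\frac12,1))$ with $\int_\R\vartheta(e^{-t})^2\dd t=1$, and $\zeta\in C_c^\infty((-2,2))$ with $\zeta=1$ on $[-1,1]$. Let $T$ be the smallest integer with $e^T\ge2\|\Lambda\|$, so that $\eps e^T\le C$. For $0\le t\le T$ put
$$J_t=A^{-1/2}\vartheta(e^{-t}\Lambda),\qquad\Gamma_t=J_t^2,\qquad\Pi_t=\zeta(-e^{-2t}\Delta).$$
Then $\int_0^T\Gamma_t\,\dd t=A^{-1}$, and $\Pi_tJ_r=J_r$ for $r\le t$. Let $B$ be a standard Brownian motion in $\K$, with filtration $\F_t$ and law $\mathbb P$, and let $W_t=\int_0^tJ_r\,\dd B_r$. The law of $W_T$ is $\mu_0$. Until Section 6, the variable $t$ is a scale parameter.

For a translation invariant, tensor-valued kernel $K(x_1,\dots,x_m)$ we set
$$[K]_t=\int|K(x_1,\dots,x_m)|\,\big(1+e^t\,{\rm diam}\{x_1,\dots,x_m\}\big)^2\,\dd x_2\cdots\dd x_m ,$$
where $|K|$ is the sum of the absolute values of the components. This norm increases with $t$, and it does not matter which variable is held fixed. Convolution operators and homogeneous polynomials are identified with their kernels, taken to be symmetric in the latter case. By H\"older's inequality,
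\begin{equation}\label{holder}
\Big|\int K\cdot f_1(x_1)\otimes\cdots\otimes f_m(x_m)\,\dd x\Big|\le[K]_t\prod_i\|f_i\|_{p_i}
\qquad\text{if }\sum_i\frac1{p_i}\le1 .
\end{equation}

\begin{lm}\label{kern}
For $0\le t\le T$ we have
$$[\Pi_t]_t\le C,\quad[J_t]_t\le Ce^{-st},\quad\sup|\Pi_t|\le Ce^{dt},\quad\sup|\Gamma_t|\le Ce^{2\alpha_0t}.$$
Moreover, for all $y\in\T$,
\begin{equation}\label{second}
\big[\Pi_t(\cdot+y)+\Pi_t(\cdot-y)-2\Pi_t\big]_t\le Ce^{2t}|y|^2 .
\end{equation}
\end{lm}

\begin{proof}
The symbol $\lambda(k)$ of $-\Delta$ is periodic and comparable to $|k|^2$ on the Brillouin zone. Its gradient is $O(|k|)$, and its derivatives of order $j\ge2$ are $O(\eps^{j-2})$. Hence, for $g\in C_c^\infty((-2,2))$, the function $g(e^{-2t}\lambda(k))$ is supported in $|k|\le Ce^t$, and its derivatives of order $j$ are $O(e^{-jt})$. We integrate by parts in the Fourier integral on $\eps\mathbb Z^d$ and then periodize. This bounds the kernel of $g(-e^{-2t}\Delta)$ by $Ce^{dt}(1+e^t|x|)^{-d-3}$.

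The bound applies to $\Pi_t$. For $t\ge2$ it also applies to $e^{st}J_t$ and $e^{2st}\Gamma_t$, for which $g$ ranges over a bounded set of test functions. For $t\le2$, the operator $J_t$ involves a bounded number of Fourier modes, and the claims about it are clear.

If $e^t|y|\le1$, we get (\ref{second}) by including the factor $2(\cos k\cdot y-1)$, whose derivatives of order $j\ge0$ are $O(e^{(2-j)t}|y|^2)$ on the support. If $e^t|y|>1$, we use $[\Pi_t(\cdot\pm y)]_t\le(1+e^t|y|)^2[\Pi_t]_t$.
\end{proof}

\subsection{The flow equation}

From now on $M$ is included in $M^{(n_0)}$, so that $V=V^z$ at $z=1$. Let $V^{(n)}_t(\phi)$ be the coefficient of $z^n$ in the formal series
$$-\log\Ex\exp\big(-V^z(\phi+W_T-W_t)\big),$$
with its constant term removed. The heat equation gives, up to constants,
\begin{equation}\label{pol}
\partial_tV^{(n)}_t=-\frac12\tr\big(\Gamma_tD^2V^{(n)}_t\big)+\frac12\sum_{n'+n''=n}\big\langle J_tDV^{(n')}_t,J_tDV^{(n'')}_t\big\rangle .
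\end{equation}
Thus $V^{(n)}_t$ is a sum of homogeneous polynomials $V_t^{n,m}$ of degrees $m=2,4,\dots,2n+2$. Their kernels are invariant under translations and under $x\mapsto-x$. We write $\Pi_tK$ for the result of applying $\Pi_t$ to the first variable of $K$, and we put
$$\omega(n,m)=(4-m)\alpha-(n-1)\kappa .$$

\begin{lm}\label{power}
For each $n$ there is a constant $C_n$ such that, for $0\le t\le T$ and all $m$,
$$[\Pi_tV^{n,m}_t]_t\le C_ne^{\omega(n,m)t}.$$
For $m\ge4$ the same bound holds without $\Pi_t$. Furthermore, $|M_\eps|\le Ce^{2\alpha T}$.
\end{lm}

\begin{proof}
We use induction, upwards in $n$ and, for fixed $n$, downwards in $m$. Consider the part of degree $m$ of the right side of (\ref{pol}). The first term has norm at most $C\sup|\Gamma_t|\,[V_t^{n,m+2}]_t$. The diameter of a union of two sets with a common point is at most the sum of their diameters. Since $J_t=J_t\Pi_t$, each of the other terms therefore has norm at most
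$$C[J_t]_t^2\,[\Pi_tV_t^{n',m'}]_t\,[\Pi_tV_t^{n'',m''}]_t,\qquad m'+m''=m+2 .$$
Now $\omega(n,m+2)+2\alpha=\omega(n,m)=\omega(n',m')+\omega(n'',m'')-2s$. Hence
\begin{equation}\label{dot}
[\partial_tV^{n,m}_t]_t\le Ce^{\omega t},\qquad\omega=\omega(n,m).
\end{equation}

The term $V^{1,4}_t=\int P$ does not depend on $t$, and $\omega(1,4)=0$. In all other cases with $m\ge4$ we have $\omega<0$ and $V^{n,m}_T=0$. We integrate (\ref{dot}) from $t$ to $T$, using $[\cdot]_t\le[\cdot]_r$ for $r\ge t$. Applying $\Pi_t$ costs only a factor $[\Pi_t]_t$.

Let $m=2$. The kernel is an even matrix-valued function $\Sigma_t(x)$; put $a_t=\int\Sigma_t$. Here $\omega=2s-n\kappa\le2\alpha<2$. If $n\le n_0$, then $\omega>0$, and $a_0$ equals $0$ or $M/2$ by the choice of the counterterms. If $n>n_0$, then $\omega<0$ and $a_T=0$. Integrating (\ref{dot}) from $0$ in the first case and from $T$ in the second gives $|a_t|\le Ce^{\omega t}$. At $t=T$ this bounds $M_\eps$. Finally, $\Sigma_T$ is supported at the origin and $\Sigma_r$ is even, so
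$$\Pi_t*\Sigma_t=a_t\Pi_t-\frac12\int_t^T\!\!\int\partial_r\Sigma_r(y)\big(\Pi_t(\cdot+y)+\Pi_t(\cdot-y)-2\Pi_t\big)\,\dd y\,\dd r .$$
By (\ref{second}) and (\ref{dot}), the last term has norm at most $C\int_t^Te^{2(t-r)}e^{\omega r}\dd r\le Ce^{\omega t}$.
\end{proof}

Fix an integer $n_1\ge n_0$ with $n_1\kappa\ge3\alpha+1$, and let $U_t=\sum_{n\le n_1}V^{(n)}_t$. Then $U_T=V$ and, up to a constant,
\begin{equation}\label{polU}
\partial_tU_t+\tfrac12\tr(\Gamma_tD^2U_t)=\tfrac12\|J_tDU_t\|_2^2-R_t .
\end{equation}
Here $R_t$ is the sum of the terms $\frac12\langle J_tDV^{(n')}_t,J_tDV^{(n'')}_t\rangle$ with $n',n''\le n_1<n'+n''$.

\begin{lm}\label{Ubound}
Let $\|\phi\|_\infty\le2e^{\alpha t}$, $k\in\{1,2,3\}$ and $\sum_{i\le k}1/p_i\le1$. Then
\begin{align}
|D^kU_t(\phi)(\Pi_tf_1,f_2,\dots,f_k)|&\le Ce^{(4-k)\alpha t}\textstyle\prod_i\|f_i\|_{p_i},\label{U}\\
|D^kR_t(\phi)(f_1,\dots,f_k)|&\le Ce^{-t}\textstyle\prod_i\|f_i\|_{p_i}.\label{Rb}
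\end{align}
For $k=3$, the operator $\Pi_t$ may be omitted in (\ref{U}). Moreover, for $1\le p\le\infty$,
\begin{equation}\label{GU}
\|\Gamma_tDU_t(\phi)\|_\infty\le Ce^{(\alpha-\kappa)t},\qquad\|\Gamma_tD^2U_t(\phi)\|_{L^p\to L^p}\le Ce^{-\kappa t}.
\end{equation}
\end{lm}

\begin{proof}
Use (\ref{holder}), Lemma \ref{power} and the identity $\omega(n,m)+(m-k)\alpha=(4-k)\alpha-(n-1)\kappa$. The quadratic terms do not contribute when $k=3$. The kernels of $R_t$ are bounded as in (\ref{dot}), with $n=n'+n''\ge n_1+1$. Finally, (\ref{GU}) follows from (\ref{U}) by duality, since $\Gamma_t=\Pi_t\Gamma_t$ and $[\Gamma_t]_t\le Ce^{-2st}$.
\end{proof}

\section{Stability estimates}

A {\em drift} is a progressively measurable process $u$ in $\K$ such that $\sup_t\Ex\|u_t\|_2^p<\infty$ for all $p$. All local martingales below are then martingales, because they have moments of all orders at fixed $\eps$. We put $I_t(u)=\int_0^tJ_ru_r\,\dd r$ and define the free energy
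\begin{equation}\label{F}
F(u)=\Ex\Big[\frac12\int_0^T\|u_t\|_2^2\,\dd t+V\big(W_T+I_T(u)\big)\Big].
\end{equation}
Since $V$ is bounded below at fixed $\eps$, the variational principle of \cite{BoD,Le} gives
\begin{equation}\label{BD}
F(u)\ge-\log\mathcal Z\qquad\text{for every drift }u.
\end{equation}
Barashkov and Gubinelli \cite{BG} used this functional to construct $\Phi^4_3$. We shall expand it about a drift built from $U_t$. The idea of using an approximate solution of the flow equation in this way appears in \cite{GM} for the sine-Gordon model.

\subsection{A reference drift}

The bounds of Lemma \ref{Ubound} hold only for small fields, so the drift must be switched off when the field is large. Let $t_0\ge1$ be an integer, to be chosen large. In this section $C$ is independent of $t_0$, while $C'$ may depend on it.

Let $j$ be an integer with $0\le j<T$. If $j<t_0$, put $\tau_j=j$. Otherwise let $\tau_j$ be the first $t\in[j,j+1]$ at which $\|W_t\|_\infty\ge e^{\alpha t}$, and let $\tau_j=j+1$ if there is none. Define
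$$\chi_t=\sum_j1_{[j,\tau_j)}(t)\quad(t<T),\qquad\chi_T=\chi_{T-},\qquad\N_j=\{\tau_j<j+1\},$$
and let $\N_T=\emptyset$. The process $\chi$ is adapted, and it vanishes before $t_0$. It has at most two jumps in $(j,j+1]$, and it has none there outside the event $\N_j\cup\N_{j+1}$. Whenever $\chi_t=1$ or $\chi_{t-}=1$, we have $\|W_t\|_\infty\le e^{\alpha t}$.

\begin{lm}\label{rare}
For every $q$ there is a constant $C'$ such that $\mathbb P(\N_j)\le C'e^{-qj}$ for all $j$. All moments of
$$\Xi=1+\sum_je^{3j}1_{\N_j}+1_{\N_{T-1}}\big(e^{\alpha T}+\|W_T\|_\infty\big)^3$$
are bounded uniformly in $\eps$.
\end{lm}

\begin{proof}
For $t\le j+1$ we have $W_t=\Pi_{j+1}W_t$. Hence $\|W_t\|_\infty\le Ce^{dj/p}\|W_t\|_p$, by Lemma \ref{kern} and Young's inequality. The variance of $W_{j+1}(x)$ is at most $C(j+1)e^{2\alpha_0j}$. Doob's inequality now gives, for $p\ge2$,
$$\Ex\sup_{t\le j+1}\|W_t\|_\infty^p\le C_p\,e^{dj}(j+1)^{p/2}e^{p\alpha_0j}.$$
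Since $\alpha>\alpha_0$, both claims follow on taking $p$ large.
\end{proof}

We define $Y$ and the reference drift $\hat u$ by
\begin{equation}\label{Y}
Y_t=W_t+I_t(\hat u),\qquad\hat u_t=-\chi_tJ_tDU_t(Y_t).
\end{equation}
This is an ordinary differential equation for $Y-W$, with locally Lipschitz coefficients. As long as $\|Y_t-W_t\|_\infty\le e^{\alpha t}$, the bound (\ref{GU}) applies and gives $\|Y_t-W_t\|_\infty\le Ce^{-\kappa t_0}e^{\alpha t}$. For large $t_0$ the solution therefore exists on $[0,T]$ and satisfies $\|Y_t-W_t\|_\infty\le e^{\alpha t}$. Consequently {\em Lemma \ref{Ubound} applies to $\phi=Y_t$ whenever $\chi_t=1$ or $\chi_{t-}=1$.}

Let $S_t=D^2U_t(Y_t)$, and let $\Phi_t$ solve $\dot\Phi_t=-\chi_t\Gamma_tS_t\Phi_t$ with $\Phi_0=1$. By (\ref{GU}), for large $t_0$,
\begin{equation}\label{Phi}
\|\Phi_t\|_{L^p\to L^p}\le2,\qquad\|\Phi_t^{-1}\|_{L^p\to L^p}\le2\qquad(1\le p\le\infty).
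\end{equation}

With a drift $v$ we associate two processes that depend linearly on it,
$$Z_t=I_t(v),\qquad\ell_t=v_t+\chi_tJ_tS_tZ_t .$$
Writing $\|\ell\|^2=\int_0^T\|\ell_t\|_2^2\,\dd t$, we measure the size of $v$ by
$$\A(v)=\Ex\|\ell\|^2,\qquad\B(v)=\Ex\|Z_T\|_4^4,\qquad G(v)=\A(v)+\B(v).$$
Since $\dot Z=-\chi\Gamma SZ+J\ell$, we have $Z_t=\Phi_t\eta_t$ with $\eta_t=\int_0^t\Phi_r^{-1}J_r\ell_r\,\dd r$. Hence
\begin{equation}\label{eta}
\|\eta_T-\eta_t\|_2\le Ce^{-st}\|\ell\|,\qquad\|\eta_T\|_4\le2\|Z_T\|_4 .
\end{equation}
In particular,
\begin{equation}\label{Zt}
\|Z_t\|_2\le C\|\ell\|\qquad\text{and}\qquad\|Z_t\|_2\le4\|Z_T\|_4+Ce^{-st}\|\ell\| .
\end{equation}

\begin{lm}\label{reg}
For every drift $v$, $\ \Ex\|\Lambda^\gamma Z_T\|_2^2\le C\,G(v)^{1-1/b}$.
\end{lm}

\begin{proof}
We have $\Lambda\le e^t$ on the range of $J_t$. By (\ref{GU}), (\ref{Zt}) and $\gamma'<\min(s,\kappa)$,
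$$\|\Lambda^{\gamma'}Z_T\|_2\le C\int_0^Te^{\gamma't}\big(e^{-st}\|\ell_t\|_2+e^{-\kappa t}\|Z_t\|_2\big)\dd t\le C\|\ell\| .$$
Also $\Ex\|Z_T\|_2^2\le\B^{1/2}$. Interpolation gives the exponent $\frac12(1+\gamma/\gamma')=1-1/b$.
\end{proof}

\subsection{Expansion of the free energy}

Because $V$ is quartic, we have the exact expansion
$$F(\hat u+v)=F(\hat u)+F_1(v)+F_2(v)+F_3(v)+F_4(v),$$
where $F_k$ is homogeneous of degree $k$. The last term is $F_4(v)=\Ex\int P(Z_T)\,\dd x\ge p_0\B(v)$.

\begin{thm}[Stability]\label{stab}
For every $\theta>0$ there are $t_0$ and $C'$, independent of $\eps$, such that for all drifts $v$
$$|F_1(v)|+\big|F_2(v)-\tfrac12\A(v)\big|+|F_3(v)|\le\theta\,G(v)+C' .$$
\end{thm}

\begin{proof}
We abbreviate $(f,\dots,f)$ by $(f^k)$. Derivatives of $U_t$ and $R_t$ are evaluated at $Y_t$. Differentiate (\ref{polU}) $k$ times and apply It\^o's formula. On $\{\chi_t=1\}$, the term $D^{k+1}U_t(f^k,\Gamma_tDU_t)$ cancels against the contribution of the drift of $Y$. Thus for fixed $f$, and up to martingale increments,
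\begin{equation}\label{ito}
\begin{aligned}
\dd\,DU_t(f)&=-DR_t(f)\,\dd t,\\
\dd\,D^2U_t(f^2)&=\big(\|J_tS_tf\|_2^2-D^2R_t(f^2)\big)\dd t,\\
\dd\,D^3U_t(f^3)&=\big(3D^3U_t(f,f,\Gamma_tS_tf)-D^3R_t(f^3)\big)\dd t .
\end{aligned}
\end{equation}
For a continuous semimartingale $\Psi$, integration by parts gives
\begin{equation}\label{parts}
\Psi_T=\int_0^T\chi_{t-}\,\dd\Psi_t+\sum_{t\le T}(\chi_t-\chi_{t-})\Psi_t+(1-\chi_T)\Psi_T .
\end{equation}
The last term is the only one that involves large fields. It vanishes outside $\N_{T-1}$. The explicit form of $V$ and the bound on $M_\eps$ give
\begin{equation}\label{term}
(1-\chi_T)\,|D^kV(Y_T)(Z_T^k)|\le C\,\Xi\,\|Z_T\|_4^k,\qquad k=1,2,3 .
\end{equation}

\smallskip\noindent{\em The linear term.} We have $F_1=\Ex\int\langle\hat u_t,v_t\rangle\dd t+\Ex\Psi_T$, where $\Psi_t=DU_t(Z_t)$. On $\{\chi_t=1\}$ the drift of $\Psi$ is $-\langle\hat u_t,v_t\rangle-DR_t(Z_t)$. Since $Z_t=\Pi_tZ_t$, the bounds (\ref{U}) and (\ref{Zt}) give $|\Psi_t|\le Ce^{3\alpha t}\|\ell\|$ at the jumps of $\chi$. By (\ref{parts}), (\ref{Rb}) and (\ref{term}),
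\begin{equation}\label{F1}
|F_1|\le C\,\Ex\big[\Xi\,(\|\ell\|+\|Z_T\|_4)\big]\le C'(\A^{1/2}+\B^{1/4}).
\end{equation}

\smallskip\noindent{\em The quadratic term.} We have $2F_2=\Ex\int\|v_t\|_2^2\,\dd t+\Ex\Psi_T$, where now $\Psi_t=D^2U_t(Z_t^2)$. On $\{\chi_t=1\}$ the drift of $\Psi$ is
$$2\langle J_tS_tZ_t,v_t\rangle+\|J_tS_tZ_t\|_2^2-D^2R_t(Z_t^2)=\|\ell_t\|_2^2-\|v_t\|_2^2-D^2R_t(Z_t^2),$$
and on $\{\chi_t=0\}$ we have $\ell_t=v_t$. Therefore
$$2F_2-\A=\Ex\Big[-\int_0^T\chi_tD^2R_t(Z_t^2)\,\dd t+\sum_t(\chi_t-\chi_{t-})\Psi_t+(1-\chi_T)\Psi_T\Big].$$
The integral is bounded by $Ce^{-t_0}\|\ell\|^2$. At a jump of $\chi$, the bound (\ref{U}) and the second bound in (\ref{Zt}) give
$$|\Psi_t|\le Ce^{2\alpha t}\|Z_T\|_4^2+Ce^{-\kappa t}\|\ell\|^2 .$$
There are no jumps before $t_0$, and at most two in each unit interval. Summing, and using Lemma \ref{rare} for the terms with $\|Z_T\|_4^2$, we obtain
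\begin{equation}\label{F2}
|2F_2-\A|\le C(e^{-t_0}+e^{-\kappa t_0})\,\A+C'\B^{1/2}.
\end{equation}

\smallskip\noindent{\em The cubic term.} We have $6F_3=\Ex\,D^3V(Y_T)(Z_T^3)$. Here we cannot work with $Z_t$, because $G$ does not control $\Ex\|Z_t\|_4^4$ for $t<T$. Instead we use the conditional expectations $\xi_j=\Ex[\eta_T|\F_j]$, $j=0,\dots,T$. Since $\eta_j$ is $\F_j$-measurable, (\ref{eta}) gives
\begin{equation}\label{xi}
\Ex\|\xi_j\|_4^4\le16\,\B,\qquad
\Ex\|\xi_{j+1}-\xi_j\|_2^2\le\Ex\|\eta_T-\eta_j\|_2^2\le Ce^{-2sj}\A .
\end{equation}
Consider the random cubic forms $\Theta_t(f)=\chi_tD^3U_t((\Phi_tf)^3)$. We have $\Theta_0=0$ and $\Phi_T\xi_T=Z_T$. By (\ref{term}), $6F_3$ differs from $\Ex\,\Theta_T(\xi_T)$ by at most $C'\B^{3/4}$. We write
\begin{equation}\label{tele}
\Theta_T(\xi_T)=\sum_{j<T}\big(\Theta_{j+1}(\xi_{j+1})-\Theta_{j+1}(\xi_j)\big)+\sum_{j<T}\big(\Theta_{j+1}(\xi_j)-\Theta_j(\xi_j)\big).
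\end{equation}

The terms of the first sum vanish for $j+1<t_0$. By (\ref{Phi}) and (\ref{U}) with exponents $2,4,4$, the others are bounded by
$$Ce^{\alpha j}\,\|\xi_{j+1}-\xi_j\|_2\,\big(\|\xi_j\|_4+\|\xi_{j+1}\|_4\big)^2 .$$
By (\ref{xi}) and $s-\alpha=\kappa/2$, the first sum contributes at most $Ce^{-\kappa t_0/2}\A^{1/2}\B^{1/2}$.

In the second sum, $\xi_j$ is known at time $j$, so we may apply It\^o's formula on $[j,j+1]$. The derivative of $\Phi_t$ cancels the first term in the last line of (\ref{ito}). Only $D^3R_t$ and the jumps of $\chi$ remain, and so
$$\big|\Ex\big[\Theta_{j+1}(\xi_j)-\Theta_j(\xi_j)\big]\big|\le C\,\Ex\big[(e^{-j}+e^{\alpha j}1_{\N_j\cup\N_{j+1}})\|\xi_j\|_4^3\big]\le C'e^{-j}\B^{3/4}.$$
Altogether,
\begin{equation}\label{F3}
|F_3|\le Ce^{-\kappa t_0/2}\A^{1/2}\B^{1/2}+C'\B^{3/4}.
\end{equation}
The theorem follows from (\ref{F1}), (\ref{F2}) and (\ref{F3}), by taking $t_0$ large and using Young's inequality.
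\end{proof}

We now put $c_0=\frac12\min(\frac12,p_0)$ and $\theta=c_0/8$, and we fix $t_0$ accordingly. From here on we no longer distinguish $C'$ from $C$. By Theorem \ref{stab} and (\ref{BD}),
\begin{equation}\label{coer}
c_0\,G(v)\le F(\hat u+v)-F(\hat u)+C\le F(\hat u+v)+\log\mathcal Z+C .
\end{equation}

\section{The logarithmic Sobolev inequality}

\subsection{The dilation estimate}

Let $\dd\Q=\mathcal Z^{-1}e^{-V(W_T)}\dd\mathbb P$, so that $W_T$ has law $\mu$ under $\Q$. Let $\rho\in C_b^\infty(\K)$ with $\inf\rho>0$, and set
$$g^\rho_t(\phi)=\Ex\,(\rho e^{-V})(\phi+W_T-W_t),\qquad
m_t=\Ex_\Q[\rho(W_T)|\F_t]=\frac{g^\rho_t(W_t)}{g^1_t(W_t)} .$$
For a level $\delta\in(0,\infty]$, let $\tau$ be the first time at which the continuous martingale $m_t$ is at most $\delta$, with $\tau=T$ if there is no such time. We define
$$h=\Ex_\Q\Big[\frac{m_T}{m_\tau}\log\frac{m_T}{m_\tau}\Big],\qquad
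\I=\Ex_\Q\Big[\frac{1_{\{\tau<T\}}}{m_\tau}\,\frac{\|\sigma D\rho\|_2^2}{\rho}(W_T)\Big].$$
If $\delta=\infty$, then $\tau=0$, and these are the relative entropy and the Fisher information of the probability measure proportional to $\rho\mu$.

\begin{lm}\label{dil}
There is a constant $C_1$, independent of $\eps$, $\rho$ and $\delta$, such that
$$h\le C_1\big(1+\I^{\,b/(b+1)}\big).$$
\end{lm}

\begin{proof}
Let $\dd\Q'=(m_T/m_\tau)\,\dd\Q$. By Girsanov's theorem, $B$ has under $\Q'$ the drift $J_tD\log g^1_t(W_t)$ before $\tau$, and the drift $J_tD\log g^\rho_t(W_t)$ from $\tau$ on. These coefficients are locally Lipschitz. The corresponding stochastic differential equation thus has a weak solution and pathwise uniqueness, and hence a strong solution. We obtain an adapted process $u$ on our original space such that $\beta=B+\int u\,\dd t$ has law $\Q'$ and generates the same filtration as $B$. Put $X=W_T+I_T(u)$, and write $\tau$ for $\tau(\beta)$. Differentiating $g_t^\rho$ under the expectation gives
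\begin{equation}\label{EL}
u_t=J_t\,\Ex\big[D\log\rho(X)-DV(X)\,\big|\,\F_t\big]\qquad\text{on }\{t\ge\tau\}.
\end{equation}
The same construction with $\Q$ in place of $\Q'$ gives $u^*$, which satisfies (\ref{EL}) with $\rho=1$ for all $t$. By uniqueness, $u=u^*$ before $\tau$. Both measures have bounded densities with respect to $\mathbb P$, so these formulas show that $u$ and $u^*$ are drifts.

The relative entropy of $\Q'$ with respect to $\mathbb P$ equals $\frac12\Ex\int\|u_t\|_2^2\,\dd t$, and likewise for $\Q$ and $u^*$; see \cite{Fo,Le}. Inserting the densities, we find
$$F(u)=h-\log\mathcal Z,\qquad F(u^*)=-\log\mathcal Z .$$
Let $v^*=u^*-\hat u$ and $v=u-u^*$. By (\ref{coer}), $G(v^*)\le C$ and $c_0G(u-\hat u)\le h+C$. Hence
\begin{equation}\label{Gv}
G(v)\le8\,G(u-\hat u)+8\,G(v^*)\le\frac{8h}{c_0}+C .
\end{equation}

We now dilate. By (\ref{BD}), the polynomial $\varphi(r)=F(u^*+rv)-F(u^*)$ has a minimum at $r=0$. Thus $\varphi(r)=b_2r^2+b_3r^3+b_4r^4$, and $\varphi(1)=h$. With $Z=I_T(v)$ and $Z^*=I_T(v^*)$, expansion about $\hat u$ gives
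$$b_4=F_4(v),\qquad b_3=F_3(v)+\Ex\int\nabla P(Z)\cdot Z^*\,\dd x .$$
The last term is bounded in absolute value by $C\B(v)^{3/4}\B(v^*)^{1/4}\le b_4+C$. Theorem \ref{stab}, (\ref{Gv}) and the choice $\theta=c_0/8$ therefore yield
\begin{equation}\label{virial}
\varphi'(1)=2h+b_3+2b_4\ge2h-\theta\,G(v)-C\ge h-C .
\end{equation}

On the other hand, $v$ is adapted and vanishes before $\tau$. So (\ref{EL}) gives
$$\varphi'(1)=\Ex\int_0^T\big\langle u_t+J_tDV(X),v_t\big\rangle\dd t=\Ex\big[1_{\{\tau<T\}}\langle D\log\rho(X),Z\rangle\big].$$
Since $\beta$ has law $\Q'$, we have $\Ex[1_{\{\tau<T\}}\|\sigma D\log\rho(X)\|_2^2]=\I$. By the Schwarz inequality, Lemma \ref{reg} and (\ref{Gv}),
$$\varphi'(1)\le C\,\I^{1/2}(1+h)^{(b-1)/2b}.$$
Together with (\ref{virial}), this proves the lemma.
\end{proof}

\subsection{The spectral gap}

With $\tau=0$, Lemma \ref{dil} is a logarithmic Sobolev inequality with a defect. To remove the defect we use small levels $\delta$. The reason this works is as follows. Suppose that $\K$ were split into two parts with almost no communication between them. The conditional probability of one part would then often become very small. Forcing the process into that part from such a moment on would cost much entropy, but almost no Fisher information.

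\begin{lm}\label{gap}
For all $f\in C_b^\infty(\K)$, $\ {\rm Var}_\mu(f)\le C\,\E(f)$.
\end{lm}

\begin{proof}
Suppose first that $\mu(f=0)\ge\frac12$ and $\int f^2\dd\mu=1$. Fix an integer $L\ge8$ with $\frac14\log L-1\ge2C_1$, and put $\rho=f^2+L^{-2L^2-1}$. The intervals $(L^{-2i-1},L^{-2i+1}]$, $1\le i\le L^2$, are disjoint. Hence one of the levels $\delta=L^{-2i}$ satisfies
$$\mu(\delta/L<\rho\le\delta L)\le L^{-2}.$$
We use this level to define $\tau$. We have $m_0>\delta$, while $m_T<\delta$ if $f(W_T)=0$. By continuity, $\Q(\tau<T)\ge\frac12$, and $m_\tau=\delta$ on this event.

Let $\varrho=m_T/m_\tau$, which equals $1$ on $\{\tau=T\}$. Optional stopping and the choice of $\delta$ give
$$\Ex_\Q[\varrho;\,\tau<T]\ge\frac12,\qquad\Ex_\Q[\varrho;\,\tau<T,\ \varrho\le L]\le\frac1L+L\cdot L^{-2}\le\frac14 .$$
Thus $\Ex_\Q[\varrho;\,\varrho>L]\ge\frac14$. Since $x\log x\ge-1$, it follows that $h\ge\frac14\log L-1\ge2C_1$. Lemma \ref{dil} now forces $\I\ge1$. But $\I\le4\E(f)/\delta$, and so $\E(f)\ge\frac14L^{-2L^2}$.

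For general $f$, let $a$ be a median. We apply what has just been proved to smooth approximations of $(f-a)_+$ and $(f-a)_-$ that vanish wherever these functions do, and we add the results.
\end{proof}

\begin{thm}[Logarithmic Sobolev inequality]\label{main}
Let $d\le4$, $d/4<s\le d/2$ and $N\ge1$, and let $P$ be any positive definite quartic form. Let $\mu$ be given by (\ref{gibbs}), and let $\gamma$ and $b$ be as in (\ref{gam}). Then (\ref{lsi}) and (\ref{slsi}) hold for all $f$ in the domain of $\E$, with a constant independent of $\eps$.
\end{thm}

\begin{proof}
It suffices to consider $f\in C_b^\infty(\K)$ with $\int f^2\dd\mu=1$. We apply Lemma \ref{dil} with $\tau=0$ and $\rho=f^2+a$, and let $a\downarrow0$. This gives
\begin{equation}\label{nash}
\Ent(f^2)\le C\big(1+\E(f)^{b/(b+1)}\big),
\end{equation}
and (\ref{slsi}) follows by Young's inequality. Next, Rothaus' inequality \cite{Rot} states that
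$$\Ent(f^2)\le\Ent\big((f-\bar f)^2\big)+2\,{\rm Var}_\mu(f),\qquad\bar f=\int f\,\dd\mu .$$
Combining it with (\ref{slsi}) for $\delta=1$ and with Lemma \ref{gap}, we obtain (\ref{lsi}).
\end{proof}

For white noise the exponent in (\ref{nash}) is $2/3$, and it cannot be lowered, even at fixed $\eps$. Indeed, let $f^2$ be proportional to $\exp(r\int\phi_1\,\dd x)$. Then $\E(f)=r^2/4$, while Laplace's method shows that $\Ent(f^2)$ grows like $r^{4/3}$.

\section{The stochastic flow}

From now on $t$ denotes time. Let $\mathcal L$ be the generator of (\ref{sde}). At fixed $\eps$ we have
$$\mathcal LH\le\tr(\sigma^2D^2H)\le C_\eps(1+H-\min H),$$
so solutions do not explode. By ellipticity, the process has a continuous transition density $p_t(\phi,\psi)$ with respect to $\mu$. As in \cite{CFL}, the Hamiltonian part of the drift plays no role in the estimates. The passage from (\ref{slsi}) to a bound on $p_t$ is that of Gross \cite{Gr} and of Davies and Simon \cite{DS}.

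\begin{thm}[Exponential relaxation]\label{flow}
Under the hypotheses of Theorem \ref{main}, there are constants $c,C>0$, independent of $\eps$ and $\Omega$, such that
\begin{align}
\tr\,e^{-t\HH}+\sup_{\phi,\psi}p_t(\phi,\psi)&\le\exp\big(C(1+t^{-b})\big)&&(t>0),\label{trace}\\
\sup_{\phi,\psi}|p_t(\phi,\psi)-1|&\le Ce^{-ct}&&(t\ge1).\label{relax}
\end{align}
The eigenvalues $0=E_0<E_1\le E_2\le\cdots$ of $\HH$ satisfy $E_k\ge c\,(\log(k+1))^{1+1/b}$.
\end{thm}

\begin{proof}
We first replace $\Omega DH$ by $\zeta(H/R)\,\Omega DH$. This vector field is smooth and compactly supported, and its flow preserves $\mu$. The modified generator is therefore associated with a sectorial form whose symmetric part is $\E$. Let $\mathcal P_t$ be its semigroup. In this proof, norms refer to $L^p(\mu)$.

Let $f$ be bounded with $\inf f>0$, let $f_r=\mathcal P_rf$, and let $p=p(r)\ge2$ be increasing. The antisymmetric part contributes nothing to $\int f_r^{p-1}\partial_rf_r\,\dd\mu$. Hence
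$$\frac{\dd}{\dd r}\log\|f_r\|_p=\frac1{p^2\|f_r\|_p^p}\Big(\dot p\,\Ent(f_r^p)-4(p-1)\,\E(f_r^{p/2})\Big).$$
We choose $p(r)=2(1-r/t)^{-b-1}$ and use (\ref{slsi}) with $\delta=2p/\dot p=2(t-r)/(b+1)$. The right side is then at most $C\dot p\,p^{-2}(1+(t-r)^{-b})$. Integrating over $0<r<t$, we get
$$\|\mathcal P_t\|_{2\to\infty}\le\exp\big(C(1+t^{-b})\big).$$
The adjoint semigroup corresponds to $-\Omega$, so the same bound holds for $\|\mathcal P_t\|_{1\to2}$, and then for $\|\mathcal P_t\|_{1\to\infty}$. By Lemma \ref{gap}, $\|\mathcal P_tf-\bar f\|_2\le e^{-ct}\|f-\bar f\|_2$. Writing $\mathcal P_t=\mathcal P_{1/2}\mathcal P_{t-1}\mathcal P_{1/2}$ gives $\|\mathcal P_tf-\bar f\|_\infty\le Ce^{-ct}\|f\|_1$ for $t\ge1$.

The modified process agrees with the original one until $|H|$ reaches $R$, and there is no explosion. Letting $R\to\infty$ therefore proves the bounds on $p_t$. Taking $\Omega=0$, we obtain $\tr\,e^{-t\HH}=\int p_t(\phi,\phi)\,\dd\mu(\phi)$, which completes the proof of (\ref{trace}).

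Finally, $(k+1)e^{-tE_k}\le\tr\,e^{-t\HH}$. For large $k$ we take $t=(4C/\log(k+1))^{1/b}$ in (\ref{trace}). For the remaining $k\ge1$ we use $E_1\ge c$.
\end{proof}

\section{The continuum limit}

We write $\mu_\eps$ for $\mu$ and identify lattice fields with their trigonometric interpolants. A {\em cylinder function} is a $C_b^\infty$ function of finitely many Fourier coefficients.

\begin{thm}
The measures $\mu_\eps$ are tight in $H^{-a}$ for every $a>d/2-s$. Every limit point as $\eps\to0$ is non-Gaussian, and it satisfies (\ref{lsi}) and (\ref{slsi}) for all cylinder functions.
\end{thm}

\begin{proof}
With $v^*$ as in the proof of Lemma \ref{dil}, $\mu_\eps$ is the law of $W_T+I_T(\hat u)+I_T(v^*)$. By (\ref{GU}) and (\ref{alpha}), $\|\Lambda^{-\alpha_0}I_T(\hat u)\|_2\le C$. By (\ref{coer}), $\Ex\|I_T(v^*)\|_4^4\le C$. Moreover, $\Ex\|\Lambda^{-a}W_T\|_2^2$ is bounded for every $a>\alpha_0$. This proves tightness. For a cylinder function, the integrands in (\ref{lsi}) and (\ref{slsi}) are bounded and continuous, and they converge uniformly as $\eps\to0$. So both inequalities pass to the limit.

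Now take $\gamma=0$. Let $\|g\|_2=1$ and $\psi(r)=\log\int e^{r\langle\phi,g\rangle}\dd\mu_\eps$. Since $\mu_\eps$ is even, $\psi'(0)=0$. By (\ref{lsi}) and (\ref{nash}),
$$r\psi'(r)-\psi(r)\le C\min(r^2,\,1+r^{4/3}),\qquad r>0 .$$
Dividing by $r^2$ and integrating gives $\psi(r)\le C(1+r^{4/3})$. An even Gaussian measure with this property is concentrated at $0$.

Let $\pi_R$ be the projection onto the modes $|k|\le R$. For small $\eps$ we have $\Ex\|\Lambda^{-\alpha_0}\pi_RW_T\|_2^2\ge c\log R$. By the bounds of the first paragraph, $\int\|\Lambda^{-\alpha_0}\pi_R\phi\|_2^2\,\dd\mu_\eps\ge1$ for some fixed $R$. The bound on $\psi$ provides uniform integrability, so this inequality persists in the limit. Hence no limit point is concentrated at $0$.
\end{proof}

Several questions remain. We have not shown that the limit point is unique, and we have not constructed the limiting dynamics. Our constants depend on the size of the torus, as they must in a phase with broken symmetry; bounds that are uniform in the volume at weak coupling would require a local version of Theorem \ref{stab}. Finally, we do not know whether (\ref{lsi}) holds for $\gamma=\min(s,4s-d)$.

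\end{document}
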